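# Faster dynamic planar distances by sparse Monge multiplication

Claude

*Autonomous unpublished manuscript*

**Abstract.** Maintaining exact distances in a changing planar graph is a basic problem in dynamic graph algorithms. Fakcharoenphol and Rao solved it in time $\tilde O(n^{2/3})$ per update and query. This exponent has stood since 2001, even for unweighted undirected graphs. We lower it for these graphs, by giving a deterministic algorithm that inserts and deletes edges of a fixed planar graph, and answers distance queries, in amortised time $\tilde O(n^{11/17})$ per operation. The algorithm carries the implicit representation of highest-score matrices, developed by Tiskin for string comparison, over to arbitrary unweighted planar graphs.

## 1 Introduction

In the *dynamic planar distance problem*, we are given a planar graph $\Gamma$ on $n$ vertices, called the *host*. Edges of $\Gamma$ are inserted into and deleted from a current graph $G\subseteq\Gamma$, online. A query asks for the exact distance in $G$ between two vertices. Fakcharoenphol and Rao [9] support updates and queries in time $\tilde O(n^{2/3})$, where $\tilde O$ hides factors polylogarithmic in $n$. Their algorithm also allows directed edges and changing weights. Later work removed logarithmic factors and admitted more general insertions [12, 14], but the exponent remains the best known [17].

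Abboud and Dahlgaard [1] proved conditional lower bounds of $n^{1/2-o(1)}$ per operation for weighted planar graphs, and $n^{1/3-o(1)}$ for unweighted ones. Faster algorithms exist for related problems: approximate distances [3], offline updates [6], reachability [7, 13], and alignment dags under string edits [5]. To our knowledge, no bound $O(n^{2/3-\varepsilon})$ was known for exact online distances, even when $\Gamma$ is a grid and all edges have unit length. We obtain such a bound for every planar host.

**Theorem 1.** *The dynamic planar distance problem for unweighted undirected graphs can be solved deterministically with amortised update time $\tilde O(n^{11/17})$, query time $\tilde O(n^{11/17})$, and preprocessing time and memory $\tilde O(n)$.*

The algorithm of [9] divides the graph into pieces of size $r$, each with $O(\sqrt r)$ boundary vertices. A query takes time $\tilde O(n/\sqrt r)$. An update recomputes the boundary distance matrix of one piece, which has about $r$ entries. To do better within this scheme, the matrix must be updated without being written down.

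Tiskin [19, 20] does this for alignment dags. He stores a boundary matrix by the nonzeros of its density matrix, and concatenates dags by multiplying these implicit representations. His recursions skip every block in which there is nothing to find. We follow this approach, which meets three difficulties in a general planar graph.

- Consecutive boundary vertices may be far apart, so the density matrix need not resemble a permutation matrix. We show that it still has only $\tilde O(r^{3/4})$ nonzeros (Section 2).
- A path may cross the common boundary of two subgraphs many times. We cut along shortest paths, and sew them back in a few segments (Section 3).
- A piece may have several holes, around which paths wind. We divide its matrix into blocks of equal winding (Section 4).

Several ingredients come from earlier work. Abboud et al. [2] used unit-Monge matrices to compress unweighted planar metrics. They reach the size bound of our Lemma 5 by a different, static encoding. Eisenstat and Klein [8] used the fact that an edge changes its status only $O(1)$ times as a source moves round a face. Removing a small breadth-first level goes back to [4, 16], and cutting between two holes to recover the Monge property to [12, 18].

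## 2 Boundary distance matrices

A matrix $A$ is *Monge* if its *density*
$$A(i,j+1)+A(i+1,j)-A(i,j)-A(i+1,j+1)$$
is nonnegative everywhere. The nonzeros of the density form the *core* of $A$. The *perimeter* of $A$ is its number of rows plus its number of columns.

The sum of the densities over a block is determined by four entries of $A$. Conversely, each entry is determined by the first row, the first column and one such sum. The *implicit representation* of $A$ consists of its first row and column, and its core stored in a range tree. It gives any entry in time $\tilde O(1)$.

**Lemma 1.** *Let a Monge matrix have perimeter $p$ and core size $\delta$. If an entry can be evaluated in time $\tau\ge1$, then the implicit representation can be computed in time $\tilde O((p+\delta)\tau)$.*

*Proof.* As in [20], split the density matrix recursively into four blocks, and discard every block with sum zero. At most $\delta$ blocks survive on each of the $O(\log p)$ levels. ∎

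We use three known results. A *Monge block* in a digraph consists of all arcs from one list of vertices to another, with nonnegative lengths forming a Monge matrix. A single arc is a $1\times1$ block.

**Lemma 2 ([10]).** *Given the implicit representations of two Monge matrices, of total perimeter $p$ and total core size $\delta$, the implicit representation of their $(\min,+)$-product can be computed in time $\tilde O(p+\delta)$.*

**Lemma 3 ([14]).** *A plane digraph of size $m$ with nonnegative lengths can be preprocessed in time $\tilde O(m)$, so that the distance from any vertex on a given face to any vertex is available in time $\tilde O(1)$.*

**Lemma 4 ([9, 12]).** *Let a digraph be a union of Monge blocks of total perimeter $p$, with entries available in time $\tilde O(1)$. The distances from one source can be computed in time $\tilde O(p)$.*

A *piece* is a simple graph, not necessarily connected, drawn on a sphere from which $O(1)$ open discs have been removed. These discs are the *holes*. A piece also has *legs*. A leg is a curve of length zero joining a vertex to its own point on the boundary of a hole, and crossing nothing. A vertex may have several legs. The distance between two legs is the distance between their vertices. Edges have unit length unless stated otherwise. A *disc graph* is a piece with one hole.

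Consider a connected disc graph with legs $t_1,\dots,t_q$ in cyclic order. *Gap* $i$ lies between $t_i$ and $t_{i+1}$, with indices taken modulo $q$. For gaps $i\ne j$, let
$$\alpha(i,j)=d(t_i,t_j)+d(t_{i+1},t_{j+1})-d(t_i,t_{j+1})-d(t_{i+1},t_j).$$
Paths joining two alternating pairs of legs must share a vertex, so $\alpha(i,j)\ge0$. We call $\{i,j\}$ a *chord* if $\alpha(i,j)>0$. Chords take the place of the seaweeds in [19].

It follows that the distances from one interval of legs to a disjoint interval form a Monge matrix, provided the intervals are listed in opposite directions. Its core consists of chords. The Monge property also holds if the two directions of an edge have different positive lengths.

Split the list of legs into halves, take the two matrices between the halves, and recurse on each half. We call the resulting matrices the *halving blocks*. Their total perimeter is $O(q\log q)$, and each chord occurs in at most two of them.

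In a disconnected disc graph, chords and halving blocks are defined for each component separately. The *implicit representation of a disc graph* consists of its list of legs, the component of each leg, and the implicit representations of all halving blocks.

A *run* is a sequence of consecutive legs in which neighbouring legs are attached to equal or adjacent vertices.

**Lemma 5.** *Let a disc graph have $m$ edges and $q$ legs, and let its legs be partitioned into $\rho$ runs. Then it has $\tilde O(q+\sqrt{m\rho})$ chords.*

*Proof.* By counting small and large cuts separately; see Appendix A. ∎

In particular, Lemmas 1, 3 and 5 compute the implicit representation of any disc graph from scratch in nearly linear time.

## 3 Fast sewing along shortest paths

Let $P=u_1\dots u_k$ be a path in a disc graph $Y$. A *seam* along $P$ is a simple curve that starts on the boundary of the hole, follows $P$, and ends in a face. It meets the graph and its legs only in $P$.

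To *cut* along the seam, we add a thin neighbourhood of it to the hole. The vertices and edges of $P$ are doubled, with one copy on each *bank*. Every other edge or leg stays on its own bank. Each new vertex copy receives a new leg. The result is again a disc graph, in which the new legs are consecutive and visit $u_1,\dots,u_k,u'_k,\dots,u'_1$.

A seam that returns to the boundary is regarded as stopping just before it. The result of the cut is then a disjoint union of two disc graphs.

**Lemma 6.** *Let $Y'$ be obtained by cutting $Y$ along a shortest path $P$. Delete a set $F$ of edges from $Y$, at most $f$ of them on $P$, and delete all their copies from $Y'$. Suppose that $Y'-F$ has $m$ edges, and $q$ legs forming $\rho$ runs. Given the implicit representation of $Y'-F$, that of $Y-F$ can be computed in time $\tilde O((f+1)(q+\sqrt{m\rho}))$.*

*Proof.* The deletions break $P$ into at most $f+1$ *segments*, some possibly single vertices. We sew them one at a time, starting from the far end of the seam. To sew a segment $\sigma$, we identify its two copies and remove the legs that the cut gave them.

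Each intermediate graph is $Y-F$ cut along an initial part of the seam. It has at most $m$ edges, $q$ legs and $\rho+1$ runs. By Lemma 5, it has at most $\delta=\tilde O(q+\sqrt{m\rho})$ chords. It therefore suffices to sew one segment in time $\tilde O(q+\delta)$.

Let $d$ and $d^*$ be the distances before and after sewing $\sigma$. For remaining legs $s,t$, define
$$C(s,t)=\min_{u\in\sigma}\bigl(d(s,u)+d(u',t)\bigr),$$
where $u,u'$ are the two copies of a vertex. We claim that
$$d^*(s,t)=\min\{d(s,t),\,C(s,t),\,C(t,s)\}.\tag{1}$$

Each finite term on the right is the length of a walk in the sewn graph. For the converse, note that identifying the remaining copies maps the sewn graph into $Y$. Hence $\sigma$ is a shortest path in the sewn graph. So some shortest path from $s$ to $t$ either avoids $\sigma$, or meets it in a single subpath. Such a path changes banks of $\sigma$ at most once, which proves (1).

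The value $C(s,t)$ is finite only when $s$ lies in the component of the first copy of $\sigma$, and $t$ in the component of the second. On these legs, $C$ is the $(\min,+)$-product of two matrices, each taken between disjoint intervals of legs of one component. List both copies of $\sigma$ in the order of $P$. The outer indices can then be ordered so that both factors are Monge, with cores of size at most $\delta$.

We compute the factors by Lemma 1, and $C$ by Lemma 2. Now (1) gives any new distance in time $\tilde O(1)$. The new components are obtained by merging those of the two copies of $\sigma$. Lemma 1 then gives the new halving blocks. ∎

## 4 Pieces with several holes

A *Monge cover* of a piece with $b$ legs is a family of Monge blocks on its legs, of total perimeter $\tilde O(b)$. Every entry must be the distance between its two legs, and every finite distance between distinct legs must occur as an entry.

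For each ordered pair of distinct holes $H,H'$, fix a simple curve $\gamma$ from $H$ to $H'$. It avoids the vertices, and crosses each edge or leg at most twice. The *class* of a walk is its signed number of crossings with $\gamma$. A class is *optimal* for two endpoints if some shortest path between them has that class.

An *oracle* for the piece returns the distance between two given legs. If they are connected and lie on different holes, it also returns one optimal class, chosen arbitrarily.

**Lemma 7.** *Let a piece have $m$ edges and $b$ legs, with positive lengths that may depend on the direction. Given its components and an oracle with query time $\tau\ge 1$, the blocks of a Monge cover can be identified in time $\tilde O(b\tau)$. If all lengths are $1$, then their cores have total size $\tilde O(b+\sqrt{mb})$.*

*Proof.* By unrolling the piece and applying Lemma 5; see Appendix B. ∎

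We also need a variant of the algorithm of [9].

**Lemma 8.** *Fix a host piece of size $O(r)$ with $O(\sqrt r)$ legs, and its curves $\gamma$. After preprocessing in time $\tilde O(r)$, the following operations on a subgraph take time $\tilde O(r^{2/3})$:*

- *inserting or deleting an edge;*
- *given vertices $x,y$, computing the distances from $x$ to $y$ and to every leg, with an optimal class for each curve.*

*Proof.* By Lemmas 3, 4 and 7; see Appendix C. ∎

We can now maintain a Monge cover in time sublinear in the size of the piece. The idea is to choose a few vertices, called *hubs*, so that paths avoiding them stay in a graph of small depth. That graph is maintained by sewing, and the hubs are handled directly.

**Algorithm 1 (Dynamic piece).**

**Input:** a host piece of size $O(r)$ with $O(\sqrt r)$ legs; a subgraph $G$; a sequence of edge insertions and deletions.

**Output:** after each update, a Monge cover of $G$, with every block in implicit representation.

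**Description.** Let $f=\lceil r^{1/12}\rceil$ and $w=\lceil r^{5/6}\rceil$. The updates are grouped into *epochs* of $f$ updates. The first two phases are performed for every ordered pair of holes $H,H'$, including $H=H'$. While working on this pair, we fill the other holes and ignore their legs.

*Start of an epoch.* Run a breadth-first search in $G$, with level $0$ consisting of the vertices that have a leg on $H$. Among levels $1,\dots,w$, choose a smallest one, possibly empty. Its $O(r/w)$ vertices become hubs. Let $B$ be the subgraph induced by the earlier levels, with its legs on $H$ and $H'$. Following breadth-first parents from any vertex of $B$ gives a shortest path with at most $w$ vertices.

We define a disc graph $Y$ as follows.

- If $H=H'$, let $Y=B$.
- If $H\ne H'$ and $B$ has a leg on $H'$, let $\pi$ be the parent path from this leg to level $0$. Let $\gamma$ run alongside $\pi$. Obtain $Y$ by cutting $B$ open along $\pi$, from $H$ to $H'$, giving new legs to both banks.
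- Otherwise, $B$ has no path from $H$ to $H'$. We do not need $Y$ or the first phase, and let $\gamma$ follow any simple dual path between the holes.

We initialise the structure of Lemma 8 with these curves.

Next, we decompose $Y$ into a binary tree of disc graphs. Call a vertex *inner* if it has no leg. Every inner vertex keeps its parent edge. The *root path* of a vertex follows parent edges up to the first vertex with a leg. A node without inner vertices is a leaf.

To split any other node, contract the boundary of its hole to a point. The parent edges of the inner vertices, together with one leg of each other vertex, form a spanning tree. By the fundamental cycle lemma of [16], some curve within a face joins two vertices $x,y$ and closes a cycle with this tree, leaving at most $2/3$ of the inner vertices strictly on each side.

Cut along the root path of $x$, ending the seam in the middle of this curve. In the resulting graph, cut along the root path of $y$, ending the seam at the same place. If $y$ was doubled by the first cut, use the copy that the curve reaches. If $x$ or $y$ is the contracted point, a single cut suffices. The node is now a disjoint union of two disc graphs, one for each side of the cycle. These are its children.

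Every root path projects onto a shortest path of $B$. It is therefore a shortest path in the graph being cut. We compute the implicit representation of every node from scratch.

The seams stay fixed throughout the epoch. A deleted edge is removed from $B$ and from all nodes. An inserted edge is never added to $B$, even if it was there before. Instead, both its endpoints become hubs. We perform the following phases at the start of the epoch and after each update.

*First phase.* We compute distances in $B$. After a deletion, we recompute the nodes that contained the edge, from the bottom up. Leaves are recomputed from scratch. Other nodes are obtained from their children by at most two applications of Lemma 6. If $H=H'$, the root now gives the required distances.

Suppose that $H\ne H'$. Let $Y_N$ consist of $N$ copies of $Y$ in a row, with neighbouring copies sewn along $\pi$. Cutting $Y_{2N}$ along its middle copy of $\pi$ gives two copies of $Y_N$. Before the deletions, this copy of $\pi$ is a shortest path, since $Y_{2N}$ projects onto $B$. Hence, Lemma 6 computes $Y_2,Y_4,\dots$ in turn. We stop at the first $N\ge2f+4$, and number the copies so that copy $0$ is a middle one.

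The deletions have broken $\pi$ into at most $f+1$ segments, each still a shortest path. Take a shortest path in $B$ between legs $s$ on $H$ and $t$ on $H'$. For each segment in turn, reroute the path along that segment between its first and last visits. The segments are disjoint, so the final path meets each of them in at most one subpath. It therefore changes banks of $\pi$ at most $f+1$ times, and lifts to $Y_N$ starting in copy $0$.

Conversely, a path in $Y_N$ from $s$ in copy $0$ to $t$ in copy $k$ projects onto a walk in $B$ of the same length and of class $k$. Minimising over $k$ gives $d_B(s,t)$ and an optimal class in $B$, in time $\tilde O(f)$.

*Second phase.* We update the structure of Lemma 8. For each hub $x$, we compute the distances and optimal classes in $G$ from $x$ to all legs.

Consider a path of $G$ that starts on $H$ and avoids all hubs. It uses no edge inserted in this epoch, and so cannot pass the chosen level. It therefore lies in $B$. Since $B\subseteq G$, we have
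$$d_G(s,t)=\min\Bigl\{d_B(s,t),\ \min_{x\text{ a hub}}\bigl(d_G(x,s)+d_G(x,t)\bigr)\Bigr\},\tag{2}$$
where $d_B(s,t)=\infty$ if $t$ is not in $B$. A term attaining the minimum also gives an optimal class. For a hub $x$, this is the class from $x$ to $t$ minus the class from $x$ to $s$. Thus (2) is an oracle for $G$.

*Third phase.* We maintain the components of $G$ in amortised time $\tilde O(1)$ per update [11]. We identify a Monge cover by Lemma 7, and compute the implicit representations of its blocks by Lemma 1.

**Cost analysis.**

*Start of an epoch.* The tree has height $O(\log r)$. Once an edge is doubled, both its endpoints have legs, so it never lies on a root path again. Hence, each edge has at most two copies on each level. All vertices of a root path but one are inner before the cut, so the cuts create $\tilde O(r)$ legs in total. The nodes therefore have total size $\tilde O(r)$, and are computed in time $\tilde O(r)$. This is $\tilde O(r/f)=\tilde O(r^{11/12})$ per update.

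*First phase.* Each node has $O(r)$ edges and $O(\sqrt r+w\log r)$ legs. A leaf therefore has size $\tilde O(w)$.

To bound the number of runs, count each original leg as a run. The other legs of a node come from $O(\log r)$ banks, each of which is initially a run. A later cut meets a bank in at most one vertex, and breaks its run in $O(1)$ places. A deletion breaks it in at most one place. So every node, and every partly cut node, has
$$O(\sqrt r+\log^2r+f\log r)=O(\sqrt r)$$
runs. A deletion affects $O(\log r)$ nodes. By Lemma 6, each takes time $\tilde O(f(w+r^{3/4}))$.

Each graph $Y_N$, whether or not it is cut in the middle, has $O(fr)$ edges, $O(f\sqrt r+w)$ legs and $O(f\sqrt r)$ runs. Each of the $O(\log f)$ doublings therefore takes time $\tilde O(f(w+fr^{3/4}))$. The cost of the phase is $\tilde O(r^{11/12})$.

*Second phase.* There are $O(r/w+f)=O(r^{1/6})$ hubs, each processed in time $\tilde O(r^{2/3})$. The cost is $\tilde O(r^{5/6})$. The oracle (2) has query time $\tau=\tilde O(r^{1/6})$.

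*Third phase.* By Lemma 7, the blocks have total perimeter $\tilde O(\sqrt r)$ and total core size $\tilde O(r^{3/4})$. The cost is $\tilde O(r^{3/4}\tau)=\tilde O(r^{11/12})$.

Overall, the amortised update time is $\tilde O(r^{11/12})$. The preprocessing time and the memory are $\tilde O(r)$.

## 5 Dynamic planar distances

We now combine the pieces. An *$r$-division* of a triangulated planar graph covers its edges by $O(n/r)$ regions of size $O(r)$. Each region shares $O(\sqrt r)$ *boundary vertices* with other regions, and these lie on $O(1)$ of its faces. Such a division can be computed in linear time [15].

**Algorithm 2 (Dynamic planar distances).**

**Input:** a planar host $\Gamma$ on $n$ vertices; a subgraph $G$; a sequence of updates and queries.

**Output:** the distance in $G$ for each query.

**Description.**

*Preprocessing.* Triangulate $\Gamma$ by edges that will never be inserted, and compute an $r$-division. Assign each edge to one region containing it. Turn each region into a host piece, by placing a hole in each of its $O(1)$ special faces and giving one leg to each boundary vertex. Initialise Algorithm 1 on every piece.

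*Update.* Pass the update to the piece that owns the edge.

*Query.* Let the query vertices be $s,t$. If $s$ is not a boundary vertex, use Lemma 8 to find its distances within its piece to the boundary vertices, and to $t$ if $t$ lies in that piece. Do the same for $t$. Represent these distances by single arcs, and apply Lemma 4 to these arcs together with all the Monge covers.

Every arc of this graph has the length of a walk in $G$. Conversely, a shortest path from $s$ to $t$ splits at boundary vertices into subpaths within single pieces, and each subpath is represented by an arc of no greater length. The answer is therefore exact.

**Cost analysis.** The preprocessing time and the memory are $O(n/r)\cdot\tilde O(r)=\tilde O(n)$. An update takes amortised time $\tilde O(r^{11/12})$. The covers have total perimeter $\tilde O(n/\sqrt r)$, so a query takes time $\tilde O(n/\sqrt r+r^{2/3})$. Setting $r=\lceil n^{12/17}\rceil$ makes both bounds $\tilde O(n^{11/17})$, and proves Theorem 1.

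Other values of $r$ give a trade-off between update and query time. The algorithm also handles changing integer weights in $\{1,\dots,W\}$, in time $\tilde O((Wn)^{11/17})$ per operation. To see this, replace each host edge $uv$ by a permanent path $u=z_0,z_1,\dots,z_{W-1}$, and add host edges $z_iv$ for all $i$. Weight $i+1$ is represented by inserting only $z_iv$.

## 6 Conclusions

We have shown that exact distances in a dynamic unweighted undirected planar graph can be maintained in time $\tilde O(n^{11/17})$ per operation, polynomially below $n^{2/3}$. A gap to the conditional lower bound of [1] remains. If a piece could be updated in time proportional to the bound of Lemma 5, then the same scheme would give $\tilde O(n^{3/5})$.

Our algorithm needs undirected edges, small integer weights and a fixed host. We leave open whether the exponent $2/3$ can be lowered for directed graphs, for arbitrary weights, or for arbitrary insertions that preserve planarity.

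## Appendix A. Proof of Lemma 5

Each run lies in one component, and remains a run there. By the Cauchy–Schwarz inequality, we may assume that the graph is connected. We may also assume that $m\ge1$.

The sum of $\alpha(i,j)$ over $j\ne i$ telescopes to $2d(t_i,t_{i+1})$. Hence, a gap within a run belongs to at most two chords. Every other chord joins two of the at most $\rho$ gaps between runs. It remains a chord if we keep only the at most $2\rho$ legs bounding these gaps.

It therefore suffices to prove that, for every integer $c\ge1$, a connected disc graph with $q$ legs has
$$O(m/c+cq\log^2(q+1))\tag{3}$$
chords. The lemma follows by applying this to the kept legs with $c=\lceil\sqrt{m/\rho}\,\rceil$.

A chord $\{i,j\}$ divides the legs into two *sides*, $t_{i+1},\dots,t_j$ and $t_{j+1},\dots,t_i$. Call it *thin* if some set of at most $c$ vertices meets every path between its sides.

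**Chords that are not thin.** The legs lie in one face. Its boundary walk visits them in cyclic order, and each step of the walk belongs to one gap.

For an edge $xy$, let $h_{xy}(v)=d(v,x)-d(v,y)\in\{-1,0,1\}$. This function does not decrease along a shortest path to $y$, and does not increase along a shortest path to $x$. So for $\theta\in\{0,1\}$, both the set $\{h_{xy}\ge\theta\}$ and its complement are connected. Two disjoint connected sets cannot alternate round a face. Hence, each of these sets occupies a cyclic interval of the walk, and $h_{xy}$ changes at most four times along the walk.

For a step $e$ from $v$ to $v'$, write $h_e=h_{vv'}$. Let $S(e)$ be the set of edges $xy$ with $h_e(x)\ne h_e(y)$. We have
$$h_e(x)-h_e(y)=h_{xy}(v)-h_{xy}(v').$$
So each edge lies in $S(e)$ for at most four steps $e$, and $\sum_e|S(e)|\le4m$.

Follow the walk from the end $v'$ of step $e$ round to its start $v$. By the interval property, $h_e$ decreases monotonically from $1$ to $-1$, and so drops at most twice. By telescoping,
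$$\alpha(i,j)=\sum_{e\text{ in gap }i}\bigl(h_e(t_j)-h_e(t_{j+1})\bigr).$$
Thus, for every chord $\{i,j\}$, some step $e$ in gap $i$ has a drop of $h_e$ in gap $j$. Charge the chord to $e$. Each step is charged at most twice.

All values of $h_e$ on one side of this chord exceed all values on the other. So every path between the sides uses an edge of $S(e)$. If the chord is not thin, then $|S(e)|>c$. There are at most $4m/c$ such steps, and hence at most $8m/c$ such chords.

**Chords crossing a thin chord.** Consider nested chords $\{i_a,j_a\}$, where
$$i_1<\dots<i_k<j_k<\dots<j_1.$$
Suppose that the legs bounding the gaps $i_a$ all lie on one side of a thin chord, and those bounding the gaps $j_a$ all lie on the other. We claim that $k<c$.

Take shortest paths for the $k+1$ nested pairs
$$(t_{i_1},t_{j_1+1}),\quad(t_{i_1+1},t_{j_1}),\quad\dots,\quad(t_{i_k+1},t_{j_k}).$$
Each of them meets the same set of at most $c$ vertices. If $k\ge c$, then two of them share a vertex. Let these be the paths for an outer pair $(s,t)$ and an inner pair $(s',t')$. Exchanging their tails gives
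$$d(s,t')+d(s',t)-d(s,t)-d(s',t')\le0.$$
The left-hand side is the sum of $\alpha(i,j)$ over the gaps $i$ between $s$ and $s'$, and the gaps $j$ between $t'$ and $t$. This sum includes one of our chords, so it is positive. This contradiction proves the claim.

**Thin chords.** Let $I,J$ be intervals of gaps, with $I$ entirely before $J$. View the thin chords in $I\times J$ as points in a matrix. Choose one, $(i,j)$, in the median nonempty row. At most $|I|+|J|$ points share its row or column.

The points $(i',j')$ with $i'<i$ and $j'<j$ cross the chosen chord. Those with a given value of $i'+j'$ are nested, so by the claim there are fewer than $c$ of them. The same holds for the points with $i'>i$ and $j'>j$. Together, these two quadrants contain at most $2c(|I|+|J|)$ points.

The other two quadrants have disjoint rows and disjoint columns, and each has at most half of the nonempty rows. Recursing on them bounds the number of thin chords in $I\times J$ by $O(c(|I|+|J|)\log q)$.

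Finally, halve the list of gaps recursively. Every chord joins the two halves of exactly one interval. Summing over the $O(\log q)$ levels gives (3). ∎

## Appendix B. Proof of Lemma 7

We treat each component and each ordered pair of holes $H,H'$ separately. The bounds add up by the Cauchy–Schwarz inequality. For $H=H'$, take the halving blocks, and apply Lemma 5 with every leg as its own run.

Let $H\ne H'$, and fill the other holes. The universal cover of the resulting annulus is an infinite strip, which the lifts of $\gamma$ divide into *sheets*. Suppose that the component has $p\ge1$ legs on $H$ and $q\ge1$ legs on $H'$. Number their lifts $s_i$ and $t_j$, for $i,j\in\mathbb Z$, from left to right, so that sheet $0$ contains the ends of $s_1,\dots,s_p$ and $t_1,\dots,t_q$.

Let $D(i,j)$ be the distance from $s_i$ to $t_j$ in the lifted component, possibly infinite. A walk of class $k$ from leg $i$ to leg $j$ lifts to a walk from $s_i$ to $t_{j+kq}$. We have $D(i+p,j+q)=D(i,j)$. By planarity,
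$$D(i,j)+D(i',j')\le D(i,j')+D(i',j)\qquad(i\le i',\ j\le j').\tag{4}$$

Let $K(i,j)$ be the set of all $k$ minimising $D(i,j+kq)$. It is finite and nonempty. For $1\le i\le p$ and $1\le j\le q$, it is the set of optimal classes. It has three properties.

(a) *$K(i,j)$ is an interval.* Write $g(k)=D(i,j+kq)$, and let $k_1<k<k_2$ with $k_1,k_2\in K(i,j)$. Apply (4) to the rows $i-(k_2-k)p$ and $i$, and the columns $j+k_1q$ and $j+kq$. This gives
$$g(k_1+k_2-k)+g(k)\le g(k_2)+g(k_1),$$
so $k\in K(i,j)$.

(b) *Both $\min K$ and $\max K$ are nondecreasing in $i$ and nonincreasing in $j$.* Let $i<i'$, $k\in K(i,j)$ and $k'\in K(i',j)$, with $k'<k$. Apply (4) to the rows $i,i'$ and the columns $j+k'q$, $j+kq$. It shows that $k'\in K(i,j)$ and $k\in K(i',j)$. The argument for $j$ is symmetric, using $D(i,j+kq)=D(i-kp,j)$.

(c) *$K(i+p,j)=K(i,j)+1$ and $K(i,j+q)=K(i,j)-1$.* This follows from periodicity.

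**Finding the blocks.** Let $k_0$ be the class returned by the oracle at $(1,1)$. By (b) and (c), every position of the $p\times q$ matrix satisfies $\min K\le k_0+1$ and $\max K\ge k_0-1$.

Given a threshold $\theta$, we mark every position *low* or *high* as follows. Query the top left position of the unmarked submatrix. If the returned class is at most $\theta$, mark the top row of this submatrix low. Otherwise, mark its left column high. By (b), low positions have $\min K\le\theta$, and high positions have $\max K>\theta$. This takes at most $p+q$ queries, and the two sets are separated by a monotone staircase.

Do this for $\theta=k_0-1$ and for $\theta=k_0$. Assign class $k_0-1$ to the positions that are low in the first marking. Among the others, assign $k_0+1$ to those that are high in the second marking, and $k_0$ to the rest. By (a), every assigned class is optimal.

Now split the matrix recursively into four blocks, stopping at any block that neither staircase passes through. On such a block the assigned class $k$ is constant. Its entries are $D(i,j+kq)$, so it is Monge by (4). The staircases pass through $O(1+(p+q)/h)$ blocks of side $h$. Each level therefore contributes perimeter $O(p+q)$, and the total is $\tilde O(b)$.

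**Bounding the cores.** Suppose that all lengths are $1$. A shortest path is simple, so together with its two legs it crosses $\gamma$ at most $2m+4$ times. Take $N=10(m+2)$ consecutive sheets, and keep the vertices, edges and legs lying entirely within them. This is a disc graph with at most $Nm$ edges and $Nb$ legs. By Lemma 5, it has $\tilde O(Nb+N\sqrt{mb})$ chords.

A core element of one of our blocks is determined by four distances, from two consecutive legs on $H$ to two consecutive legs on $H'$. All four are attained by shortest paths of the same class. Lift these paths so that they start in a sheet at least $2m+5$ sheets away from both ends. There are at least $N/2$ such sheets.

The lifted paths stay in the disc graph and are shortest there. So each of these sheets gives a chord. Different sheets, and different core elements, give different chords. Dividing by $N/2$ bounds the total core size by $\tilde O(b+\sqrt{mb})$. ∎

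## Appendix C. Proof of Lemma 8

We keep one structure for each curve $\gamma$, or a single structure if there is only one hole. Give each directed edge $e$ the length $\Lambda+\lambda(e)$, where $\lambda(e)$ is its signed number of crossings with $\gamma$, and $\Lambda$ is a sufficiently large multiple of $r$. Simple paths have class $O(r)$. So a shortest path under the new lengths is also shortest under the old ones, and its new length determines both its old length and its class. The crossings of a leg are added at the end.

Contract each hole to a vertex, so that the legs become edges. Triangulate, compute an $r^{2/3}$-division, and assign each edge to one region. Then discard the triangulating edges, reopen the holes, and give a leg to each boundary vertex of each region. We obtain $O(r^{1/3})$ subpieces, each of size $O(r^{2/3})$ and with $O(1)$ holes. They have $O(r^{2/3})$ legs in total, including the original ones.

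For each subpiece, Lemma 3 gives an oracle with query time $\tilde O(1)$. Its own optimal classes are obtained by perturbing the lengths once more in the same way, for each pair of its holes. Lemma 7 then gives a Monge cover, whose entries are evaluated by this oracle. All this takes time $\tilde O(r^{2/3})$ per subpiece, and an update recomputes just one subpiece.

To answer a query, apply Lemma 4 to all the covers, together with the individual arcs of one subpiece containing $x$ and one containing $y$. The total perimeter is $\tilde O(r^{2/3})$. Splitting shortest paths at boundary vertices shows that the resulting distances to $y$ and to the original legs are exact. ∎
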